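\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=black]{hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\defeq}{\coloneqq}
\newcommand{\tf}{\tilde f}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{leftmargin=2.6em,label=\textup{(\roman*)},itemsep=3pt,topsep=5pt}

\title[Optimal linearization conditions for $C^2$ circle diffeomorphisms]
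{On $C^2$ circle diffeomorphisms with arbitrary irrational rotation number:
optimal linearization conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37E10; Secondary 37C15, 11J70}
\keywords{Circle diffeomorphisms, moduli of continuity, linearization, singular conjugacy}

\begin{document}

\begin{abstract}
For every irrational $\alpha$ and every concave modulus of continuity $\omega$, we determine whether all circle diffeomorphisms with rotation number $\alpha$ and $\omega$-continuous second derivative are $C^1$ conjugate to the rotation. We also find the necessary and sufficient conditions for absolutely continuous conjugacy, and for $C^1$ conjugacy of all maps near the rotation. The local and global conditions differ in general. For $\alpha$ of constant type both reduce to $\int_0\omega(t)\,t^{-1}(\ln(1/t))^{-1/2}dt<\infty$, so the half-Dini condition of Li and Wang cannot be relaxed for any modulus. For moduli of logarithmic type and arbitrary $\alpha$, both reduce to the convergence of one explicit series in the partial quotients.
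\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\T\defeq\R/\Z$, let $\alpha\in(0,1)$ be irrational, and put $R_\alpha(x)\defeq x+\alpha$. We denote by $\mathcal F^2_\alpha$ the set of lifts $F$ of orientation-preserving $C^2$ circle diffeomorphisms with rotation number $\rho(F)=\alpha$. By Denjoy's theorem, each such $F$ has a unique \emph{normalized conjugacy}, an increasing homeomorphism $h$ with
\[
F\circ h=h\circ R_\alpha,\qquad h(0)=0,\qquad h(x+1)=h(x)+1.
\]
We call $F$ \emph{$C^1$ linearizable} if $h$ is a $C^1$ diffeomorphism.

Let $a_1,a_2,\dots$ be the partial quotients of $\alpha$ and $p_n/q_n$ its convergents, with $(p_{-1},q_{-1})=(1,0)$ and $(p_0,q_0)=(0,1)$. Put $\delta_n\defeq|q_n\alpha-p_n|$ and $\alpha_n\defeq\delta_n/\delta_{n-1}$. For $n\ge0$,
\begin{equation}\label{eq:cf}
\tfrac12<q_n\delta_{n-1}\le1,\qquad \tfrac12<a_{n+1}\alpha_n<1,\qquad
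\alpha_n\alpha_{n+1}<\tfrac12,\qquad q_{n+2}\ge2q_n.
\end{equation}

\subsection{Background and motivation}

The global theory of smooth linearization was founded by Herman \cite{Her79} and Yoccoz \cite{Yoc84}. Between $C^2$ and $C^3$ it was developed by Sinai and Khanin \cite{SK89}, Katznelson and Ornstein \cite{KO89D}, and Khanin and Teplinsky \cite{KT09}. In particular, a $C^{2+s}$ map is $C^1$ linearizable if $a_{n+1}=O(q_n^{s'})$ for some $s'<s\le1$. In the class $C^2$, the conjugacy is always absolutely continuous when $\alpha$ is of constant type, that is, when $(a_n)$ is bounded \cite{KO89}. This fails for every other $\alpha$ \cite{HS82}.

Tong, Xiao and Li \cite{TXL} gave a sufficient condition for $C^1$ linearization in terms of a modulus of continuity $\omega$ of $F''$ and a majorant of $(a_n)$. For constant type it is the Dini condition. Li and Wang \cite{LW} recently showed that for constant type $F''\in B^0_{2,1}$ is enough. Hence so is the finiteness of
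\[
\mathcal D_\beta(\omega)\defeq\int_0^{1/e}\frac{\omega(t)}{t(\ln(1/t))^\beta}\,dt
\]
for $\beta=1/2$. Their main theorem gives, again for constant type, maps near $R_\alpha$ whose conjugacy is not Lipschitz, although $F''\in B^0_{2,q}$ for all $q>1$ and $\mathcal D_\beta<\infty$ for all $\beta>1/2$. This fixes the critical exponent for a null set of rotation numbers. It does not decide individual moduli at that exponent, and it does not treat unbounded partial quotients.

\smallskip
\noindent\textbf{Question.} {\it For exactly which pairs $(\alpha,\omega)$ is every $F\in\mathcal F^2_\alpha$ with $\omega$-continuous second derivative $C^1$ linearizable?}
\smallskip

We answer this question for all pairs. As in Yoccoz's analytic theory \cite{Yoc02}, there is one optimal condition near the rotation and a stronger one for the global problem.

\subsection{Moduli and arithmetic conditions}

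A \emph{modulus} is a continuous, concave, nondecreasing function $\omega\colon[0,\infty)\to[0,1]$ with $\omega(0)=0$ and $\omega(1)=1$. Thus $\omega(t)/t$ is nonincreasing, and $\omega(t)\ge t$ on $[0,1]$. Put
\[
[u]_\omega\defeq\sup_{x\ne y}\frac{|u(x)-u(y)|}{\omega(|x-y|)},\qquad
\mathcal F_\alpha^{2,\omega}\defeq\{F\in\mathcal F^2_\alpha:[F'']_\omega<\infty\}.
\]
Every $F\in\mathcal F^2_\alpha$ lies in one of these classes. Each of $F-R_\alpha$, $F'-1$ and $F''$ has a zero, so $[F'']_\omega$ bounds the $C^2$ distance from $F$ to $R_\alpha$.

\begin{definition}[The local sum]
Let $t_0\defeq1$, and let $t_{i+1}$ be the largest $t\in(0,t_i)$ such that
\[
\omega(t)\le\omega(t_i)/2\qquad\text{and}\qquad\omega(t)/t\ge2\,\omega(t_i)/t_i.
\]
If there is no such $t$, put $t_{i+1}\defeq0$ and stop. The \emph{blocks} $\Omega_i\defeq(t_{i+1},t_i]$ partition $(0,1]$. Define
\[
S(\alpha,\omega)\defeq\sum_i\Bigl(\sum_{n\ge0:\ 1/q_n\in\Omega_i}a_{n+1}^2\,\omega(1/q_n)^2\Bigr)^{1/2}\in[1,\infty].
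\]
\end{definition}

\begin{definition}[Admissible sequences]
For sequences $c_n\ge0$ and $L_n>0$, indexed by $n\ge0$, let
\[
\|c\|_L\defeq\sup_{0<t\le1}\frac1{\omega(t)}\Bigl(\sum_nc_n^2\min\{1,t/L_n\}^2\Bigr)^{1/2}.
\]
We write $\|c\|_{1/q}$ when $L_n=1/q_n$. A nonnegative sequence $c\in\ell^2$ is \emph{admissible} for $(\alpha,\omega)$ if
\[
\|c\|_{L(c)}<\infty,\qquad\text{where}\quad
L_n(c)\defeq\frac1{q_n}\prod_{0\le j<n}\bigl(1+a_{j+1}^2c_j^2\bigr)^{1/2}.
\]
\end{definition}

Both definitions involve only $\omega$ and the continued fraction of $\alpha$. In the proofs, $c_n$ measures the part of $F''$ that acts on $F^{q_n}$, and $L_n(c)$ is the length of a Lebesgue-typical interval of the $n$th dynamical partition.

\subsection{Main results}

Let $\alpha$ be any irrational number in $(0,1)$ and let $\omega$ be any modulus.

\begin{theorem}[The optimal local condition]\label{thm:local}
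There is an absolute constant $\varepsilon_0>0$ such that the following hold.
\begin{enumerate}
\item If $S(\alpha,\omega)=\infty$, then for every $\varepsilon>0$ there is $F\in\mathcal F^2_\alpha$ with $[F'']_\omega<\varepsilon$ whose normalized conjugacy is not Lipschitz.
\item If $S(\alpha,\omega)<\infty$, then every $F\in\mathcal F^2_\alpha$ with $[F'']_\omega\le\varepsilon_0/S(\alpha,\omega)$ is $C^1$ linearizable.
\end{enumerate}
\end{theorem}

\begin{theorem}[The optimal global conditions]\label{thm:global}
\leavevmode
\begin{enumerate}
\item Every $F\in\mathcal F^{2,\omega}_\alpha$ is $C^1$ linearizable if and only if
\begin{equation}\label{eq:H1}
\sum_na_{n+1}c_n<\infty\quad\text{for every admissible }c.
\end{equation}
If \eqref{eq:H1} fails, some $F\in\mathcal F^{2,\omega}_\alpha$ has a conjugacy that is not Lipschitz.
\item Every $F\in\mathcal F^{2,\omega}_\alpha$ has an absolutely continuous conjugacy if and only if
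\begin{equation}\label{eq:H2}
\sum_na_{n+1}^2c_n^2<\infty\quad\text{for every admissible }c.
\end{equation}
If \eqref{eq:H2} fails, some $F\in\mathcal F^{2,\omega}_\alpha$ has a singular conjugacy.
\end{enumerate}
\end{theorem}

In two broad cases the local and global conditions coincide and have a closed form.

\begin{corollary}[Constant type, arbitrary modulus]\label{cor:ct}
Let $\alpha$ be of constant type. Then \eqref{eq:H1} and $S(\alpha,\omega)<\infty$ are both equivalent to $\mathcal D_{1/2}(\omega)<\infty$.
\end{corollary}

\begin{corollary}[Logarithmic moduli, arbitrary rotation number]\label{cor:log}
Suppose that $\omega(t)\le C\omega(t^2)$ on $(0,1]$ for some $C$. Then \eqref{eq:H1} and $S(\alpha,\omega)<\infty$ are both equivalent to
\begin{equation}\label{eq:series}
\sum_{n\ge0}\frac{a_{n+1}^2}{\sqrt{a_1^2+\dots+a_{n+1}^2}}\;\omega\Bigl(\frac1{q_n}\Bigr)<\infty.
\end{equation}
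\end{corollary}

\begin{remark}[Comparison with the theorem of Li and Wang]
That $\mathcal D_{1/2}(\omega)<\infty$ suffices for constant type is due to \cite{LW}. The converse is new. The modulus $\omega(t)\asymp(\ln(1/t))^{-1/2}$ already yields their counterexamples. Indeed, by Jackson's theorem the part of $F''$ with frequencies above $2^j$ then has $L^2$ norm $O(j^{-1/2}[F'']_\omega)$, and H\"older's inequality on dyadic ranges of $j$ bounds every $B^0_{2,q}$ norm with $q>1$. Corollary~\ref{cor:ct} also gives smoother counterexamples, for instance with modulus $(\ln(1/t))^{-1/2}(\ln\ln(1/t))^{-1}$. We do not address their $B^0_{2,1}$ theorem, whose hypothesis is not a condition on the modulus.
\end{remark}

\begin{remark}[Dependence of the threshold on $\alpha$]
For $\omega(t)\asymp(\ln(1/t))^{-s}$, condition \eqref{eq:series} reads $s>1/2$ for constant type. For almost every $\alpha$ it reads $s>1$, since then $\ln q_n\asymp n$, $a_1+\dots+a_n=n^{1+o(1)}$ and $\sup a_n/n=\infty$. For $\alpha=e-2$ the series is comparable to $\sum n^{1/2}(n\ln n)^{-s}$, so the condition is $s\ge3/2$, endpoint included.
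\end{remark}

\begin{remark}[The local condition is not globally sufficient]
Let $\omega(t)=\min\{t,1\}$. There is a single block, and $S^2=\sum(a_{n+1}/q_n)^2$. Define $\alpha$ by $a_{n+1}=\lceil q_n/(n+1)\rceil$, so that $S<\infty$. For $c_n=1/a_{n+1}$ we have $L_n(c)=2^{n/2}/q_n$ and $\|c\|_{L(c)}^2\le\sum(n+1)^22^{-n}$. Thus \eqref{eq:H2} fails. All maps in $\mathcal F^{2,\omega}_\alpha$ near $R_\alpha$ are $C^1$ linearizable, yet some map in this class has a singular conjugacy.
\end{remark}

\subsection{Outline of the proofs and organization of the paper}

The counterexamples are built one dynamical partition at a time. At stage $n$ we change $F''$ by at most $c_n$, keeping the rotation number and the first $q_n$ points of an orbit exactly fixed. This distorts the following partitions by an amount of order $a_{n+1}c_n$, and later stages cannot undo the distortion. A stopping rule, of the kind used for martingales, keeps the sum of the perturbations uniformly bounded under an $\ell^2$ condition on the amplitudes. Singularity is detected by a Hellinger integral, as in Kakutani's theorem on product measures.

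For linearization, we attach an admissible sequence to each $F\in\mathcal F^{2,\omega}_\alpha$. We use cross-ratio distortion, following \cite{KT09}, and an averaging identity from \cite{Yoc84}. The idea of exploiting orthogonality between dynamical scales comes from \cite{KO89}. The discretization of $\omega$ into blocks is that of Oskolkov \cite{Osk77}. The additional ingredients are a square-function bound valid for all moduli and a recursion for the typical length of an interval.

Section~\ref{sec:scales} contains the common tools. Sections~\ref{sec:pert} and~\ref{sec:constr} give the counterexamples. Section~\ref{sec:rigid} proves linearization and completes the proofs of the theorems. Section~\ref{sec:explicit} proves the corollaries. We write $X\lesssim Y$ for $X\le CY$, and $X\asymp Y$ for $X\lesssim Y\lesssim X$.

\section{Scales and almost orthogonality}\label{sec:scales}

\subsection{The blocks of a modulus}

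Each block is \emph{flat}, meaning that $\omega\ge\omega(t_i)/2$ on $\Omega_i$, or \emph{linear}, meaning that $\omega(t)/t\le2\omega(t_i)/t_i$ on $\Omega_i$. Otherwise, by monotonicity, both inequalities would fail at one point of $\Omega_i$, contrary to the choice of $t_{i+1}$. A block with $t_{i+1}=0$ is linear. Put
\[
H_i\defeq\omega(t_i)\le2^{-i},\qquad H_i'\defeq\sup_{t\in\Omega_i}\omega(t)/t<\infty.
\]

\begin{lemma}\label{lem:blocks}
\leavevmode
\begin{enumerate}
\item For $0<t\le1$ we have $\sum_i\min\{H_i,tH_i'\}\le6\omega(t)$.
\item If all $L_n\le1$ and $K^2\defeq\sup_i\sum_{L_n\in\Omega_i}c_n^2/\omega(L_n)^2$, then $K/2\le\|c\|_L\le6K$.
\item If $S=S(\alpha,\omega)<\infty$, then $\sum a_{n+1}c_n\le2S\|c\|_{1/q}$. If $S=\infty$, there is $c\ge0$ with $\|c\|_{1/q}<\infty$ and $\sum a_{n+1}c_n=\infty$.
\item If $c\in\ell^2$, then $L_n(c)=O((3/4)^n)$.
\end{enumerate}
\end{lemma}

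\begin{proof}
(i) Let $t\in\Omega_k$. Summing geometric series gives $\sum_{i>k}H_i\le2\omega(t)$ and $\sum_{i<k}H_i'\le2\omega(t)/t$. The term $i=k$ is at most $2\omega(t)$ because $\Omega_k$ is flat or linear.

(ii) For $L\in\Omega_i$ we have $\omega(L)\min\{1,t/L\}\le\min\{H_i,tH'_i\}$, so (i) gives the upper bound. For the lower bound, take $t=t_i$ if $\Omega_i$ is flat, and let $t\downarrow t_{i+1}$ if it is linear.

(iii) This follows from (ii) and $\ell^2$ duality in each block.

(iv) By \eqref{eq:cf}, $L_n(c)\le2\prod_{j<n}(\alpha_j^2+c_j^2)^{1/2}$. Two consecutive factors have product at most $1/2+o(1)$.
\end{proof}

\subsection{Denjoy estimates}

Let $f\in\mathcal F^2_\alpha$ and $V\defeq\int_\T|f''/f'|$. Let $\mu$ be the invariant probability measure, lifted to $\R$ when convenient. For $n\ge-1$, put $f_n\defeq f^{q_n}-p_n$, let $I_n(x)$ be the interval with endpoints $x$ and $f_n(x)$, and put $m_n(x)\defeq|I_n(x)|$. Then $\mu(I_n(x))=\delta_n$.

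We recall two classical facts \cite{Her79}. The arcs $f^jI_{n-1}(x)$, $0\le j<q_n$, have disjoint interiors, and $|\ln Df_n|\le V$. They have the following standard consequences, with constants depending only on the integer $k$ and on an upper bound for $V$.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item If $\mu(J)\le k\delta_{n-1}$, the arcs $f^jJ$, $0\le j<q_n$, overlap with multiplicity at most $k$. For $0\le j\le kq_n$, the map $f^j$ has bounded distortion on $J$. In particular $Df^j\asymp(m_{n-1}\circ f^j)/m_{n-1}$, so $f^j$ preserves the measure $dy/m_{n-1}(y)$ up to a bounded factor.
\item If $x\in J$ and $\delta_n\le\mu(J)\le k\delta_n$, then $|J|\asymp m_n(x)$.
\item There is $\lambda<1$ such that $m_l\lesssim\lambda^{l-n}m_n$ for $l\ge n\ge-1$.
\end{enumerate}
For (D2), compare $J$ with boundedly many consecutive intervals $f_n^iI_n(x)$. For (D3), note that $m_{n+1}\le e^Vm_n$, and that $I_n(x)\supset I_{n+2}(x)\cup f_{n+2}I_{n+2}(x)$ gives $(1+e^{-V})m_{n+2}\le m_n$.

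\subsection{Packets}

An \emph{$n$-packet} is the periodization $u$ of a finite sum $\sum u_j$ with the following properties. Each $u_j$ has bounded variation on $\R$, has integral zero, and vanishes outside an interval $J_j$ with $\delta_{n-1}\le\mu(J_j)\le100\delta_{n-1}$. The $J_j$ overlap on $\T$ with multiplicity at most $100$. The \emph{size} of the packet is
\[
\langle u\rangle\defeq\Bigl(\sum_j(\Var u_j)^2|J_j|\Bigr)^{1/2}.
\]
For $\varphi\in L^2(\T)$, let $\|\varphi\|_{(n)}$ be the supremum of $|\int_\T\varphi u|$ over all $n$-packets of size at most $1$.

\begin{lemma}\label{lem:orth}
If $u^{(n)}$ is an $n$-packet for each $n$ in a finite set, then $\|\sum_n u^{(n)}\|_2^2\lesssim\sum_n\langle u^{(n)}\rangle^2$. Moreover, $\sum_{n\ge0}\|\varphi\|_{(n)}^2\lesssim\|\varphi\|_2^2$.
\end{lemma}

\begin{proof}
Let $u$ be an $n$-packet, and let $v$ be an $l$-packet with $l\ge n$, pieces $v_k$ and intervals $J'_k$. To compute $\int_\T uv$, pair each $u_j$ with those integer translates of the $v_k$ whose intervals meet $J_j$. Let $V_{jk}$ be the variation of $u_j$ on the interior of $J_k'$. Since $\int v_k=0$,
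\[
\Bigl|\int u_jv_k\Bigr|\le V_{jk}(\Var v_k)|J_k'|.
\]
For these pairs $|J_k'|\lesssim\lambda^{l-n}|J_j|$ by (D2) and (D3). Also $\sum_kV_{jk}\le100\Var u_j$. Comparison of $\mu$-measures shows that each $v_k$ occurs in boundedly many pairs. The Cauchy--Schwarz inequality now gives $|\int_\T uv|\lesssim\lambda^{(l-n)/2}\langle u\rangle\langle v\rangle$, which implies the first assertion. The second is its dual.
\end{proof}

\section{Two perturbations with a fixed dynamical partition}\label{sec:pert}

All maps in this section have second derivative bounded by $1/5$, so all constants are absolute. For such maps in $\mathcal F^2_\alpha$ we have $V\le1/4$, and each $m_n$ is $1$-Lipschitz.

Let $n\ge3$ and $x_j\defeq f^j(0)$. Let $P_n=P_n(f)$ be the partition of $\T$ by the points $x_j$, $0\le j<q_n$. Each of its $q_n$ atoms $A$ consists of one \emph{floor} $I^j\defeq I_{n-1}(x_j)$, $0\le j<q_n$, and possibly an adjacent interval of $\mu$-measure $\delta_n$. Hence $1/(2q_n)<\mu(A)<2/q_n$, and $m_{n-1}\asymp|A|$ on $A$. Any $2q_n$ consecutive points of an orbit visit each closed atom at least once and at most four times. Define
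\[
w_n|_A\defeq\frac{|A|}{\mu(A)},\qquad E_n(f)\defeq\int_\T w_n^{-\theta}\,dx,\qquad\theta\defeq\frac1{10}.
\]
The values of $w_n$ are difference quotients of the conjugacy. The sequence $\max w_n$ is nondecreasing, and $E_n(f)$ is nonincreasing by Jensen's inequality.

Fix $f\in\mathcal F^2_\alpha$ with $\|f''\|_\infty\le1/10$, a number $0<c\le1/10$, and a family $\mathcal G$ of atoms of $P_n$ of total length at least $1/2$. Put $\epsilon\defeq a_{n+1}c$. A \emph{perturbation} is a map $\tf=f+\xi\in\mathcal F^2_\alpha$, where $\xi\in C^4(\T)$ vanishes outside the atoms of $\mathcal G$, vanishes with four derivatives at their endpoints, and satisfies
\begin{equation}\label{eq:xi}
|D^k\xi|\le c|A|^{2-k}\quad\text{on each }A\in\mathcal G,\qquad0\le k\le4.
\end{equation}
We allow $\xi=0$, and we mark objects attached to $\tf$ by a tilde. Note that $\tilde x_j=x_j$ for $0\le j\le q_n$. Since the rotation numbers agree, $\tilde P_l=P_l$ and $\tilde w_l=w_l$ for $l\le n$, and $\tilde x_j$ lies in the same lifted atom of $P_n$ as $x_j$ for every $j$.

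\begin{proposition}\label{prop:step}
There is an absolute constant $\gamma>0$ such that:
\begin{enumerate}
\item some perturbation satisfies $\max\tilde w_{n+14}\ge(1+\gamma\min\{1,\epsilon\})\max w_n$;
\item if $a_{n+1}\ge100$, some perturbation satisfies $E_{n+1}(\tf)\le(1+\gamma^2\epsilon^2)^{-\theta/2}E_n(f)$.
\end{enumerate}
\end{proposition}

\subsection{Moving orbit points}

Let $\nu$ be the least index with $r\defeq q_\nu/q_n\ge100$. Then $n<\nu\le n+14$, $r\ge a_{n+1}$ and $q_{\nu-1}<100q_n$. For $A\in P_n$, put
\[
\Delta_f(A)\defeq\max_J\Bigl|\frac{|J|}{|A|}-\frac{\mu(J)}{\mu(A)}\Bigr|,
\]
where $J\subset A$ ranges over the intervals that are unions of atoms of $P_\nu(f)$.

\begin{lemma}\label{lem:small}
There is a perturbation such that $\max\{\Delta_f(A),\Delta_{\tf}(A)\}\gtrsim\min\{1,\epsilon\}$ for every $A\in P_n$.
\end{lemma}

\begin{proof}
Replace $c$ by $\min\{c,1/r\}$. It suffices to obtain the lower bound $\gtrsim cr$.

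\smallskip\noindent\emph{Separation.}
Let $Q\defeq\lfloor q_\nu/20\rfloor$, so that $Q\ge5q_n$ and $Q\ge q_\nu/25$. Put $T_i\defeq[iQ,(i+1)Q)\cap\Z$ for $0\le i\le8$. For $Q\le j\le9Q$ we have $1/50\le j\delta_{\nu-1}<1/2$, and therefore
\begin{equation}\label{eq:sep}
\dist(j\alpha,\Z)\ge\frac{\dist(jq_{\nu-1}\alpha,\Z)}{q_{\nu-1}}
=\frac{j\delta_{\nu-1}}{q_{\nu-1}}\ge\frac{\sigma_0}{q_n},\qquad\sigma_0\defeq\frac1{5000}.
\end{equation}
For a small absolute constant $\sigma_1>0$, we may assume the following.
\begin{itemize}
\item[($*$)] If an interval $J\subset A'\in P_n$ is a union of atoms of $P_\nu$ and $\mu(J)\ge\sigma_0/q_n$, then $|J|\ge\sigma_1|A'|$.
\end{itemize}
Indeed, if $r\le16/\sigma_0$, then ($*$) follows from (D2). Suppose that $r>16/\sigma_0$ and that $J$ violates ($*$). Shrink $J$ so that $\mu(J)=\sigma_0/q_n$. Given $A\in P_n$, some $f^jJ$ with $0\le j<2q_n$ has its $\mu$-midpoint in $A$, and $|f^jJ|\lesssim\sigma_1|A|$ by (D1). The atoms of $P_\nu$ inside $A\cap f^jJ$ have total measure at least $\sigma_0/(2q_n)-4/q_\nu\ge\sigma_0\mu(A)/8$. So $\Delta_f(A)\ge\sigma_0/8-C\sigma_1\ge\sigma_0/16$ for every $A$, and $\xi=0$ proves the lemma.

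\smallskip\noindent\emph{Choice of the perturbation.}
Let $j\in T_2$ and $k\in[0,9Q)\setminus(T_1\cup T_2\cup T_3)$. If $x_j$ and $x_k$ lie in the same atom $A'$, they are at least $\sigma_1|A'|$ apart, by \eqref{eq:sep} and ($*$). This applies in particular when $x_k$ is an endpoint of $A'$. In each $A'\in\mathcal G$, take the indicator of the $\sigma_1|A'|/2$-neighborhood of $\{x_j\in A':j\in T_2\}$, mollify it at scale $\sigma_1|A'|/4$, and multiply by $c|A'|^2/C$. For large $C$ we obtain $\xi_+\ge0$ satisfying \eqref{eq:xi}, with
\[
\xi_+(x_j)\asymp c|A'|^2\quad(j\in T_2,\ x_j\in A'\in\mathcal G),\qquad \xi_+(x_k)=0\quad\text{for all $k$ as above}.
\]
Construct $\xi_-\ge0$ in the same way, with $T_5,T_6,T_7$ in place of $T_1,T_2,T_3$. Since $\rho(f-\xi_-)\le\alpha\le\rho(f+\xi_+)$, there is $\tau\in[0,1]$ for which $\xi\defeq(1-\tau)\xi_+-\tau\xi_-$ gives $\rho(\tf)=\alpha$. Put $i\defeq2$ if $\tau\le1/2$, and $i\defeq6$ otherwise.

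\smallskip\noindent\emph{The total displacement.}
Let $A_j\in P_n$ contain $x_j$, and let $G_j$ be the interval between $x_j$ and $\tf^{-1}(x_{j+1})$. Then $G_j\subset A_j$, because $\tf A_j=fA_j$, and $|G_j|\asymp|\xi(x_j)|$. For $k<l$, the intervals
\begin{equation}\label{eq:chain}
\tf^{\,l-j}G_j,\quad k\le j<l,\qquad\text{form a chain joining }\tf^{\,l-k}(x_k)\text{ to }x_l.
\end{equation}
First take $l=k+q_{\nu-1}$. By (D1), the chain has $dy/\tilde m_{n-1}$-measure $\lesssim\sum_{k\le j<l}c|A_j|\lesssim c$. As $\tilde m_{n-1}$ is $1$-Lipschitz, the distance between its ends is $\lesssim c|A_l|\asymp c|A_k|$. As $\tilde m_{\nu-1}$ is also $1$-Lipschitz, it follows that
\begin{equation}\label{eq:mupper}
\tilde m_{\nu-1}\le m_{\nu-1}(x_k)+Cc|A_k|\quad\text{on }G_k,\qquad\text{for every }k.
\end{equation}
Let $\Theta$ be the measure $dy/\tilde m_{\nu-1}(y)$. An atom $A'\in\mathcal G$ contains $\asymp r$ points $x_j$ with $j\in T_i$. The corresponding intervals $I_{\nu-1}(x_j)$ have disjoint interiors, and their total length is $\lesssim|A'|$. By \eqref{eq:mupper}, the Cauchy--Schwarz inequality and $cr\le1$,
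\[
\sum_{j\in T_i,\ x_j\in A'}\Theta(G_j)\gtrsim c|A'|^2\,\frac{r^2}{|A'|+cr|A'|}\gtrsim cr^2|A'|.
\]
Summing over $\mathcal G$ gives $\sum_{j\in T_i}\Theta(G_j)\gtrsim cr^2$.

\smallskip\noindent\emph{Detection in a given atom.}
Fix $A\in P_n$ and put $\Delta\defeq\max\{\Delta_f(A),\Delta_{\tf}(A)\}$. Choose $k\in T_{i-2}$ and $l\in T_{i+2}$ with $x_k,x_l\in A$. The numbers $\xi(x_j)$, $k\le j<l$, are all nonnegative or all nonpositive, so the chain \eqref{eq:chain} is monotone. Let $J_k$ be the interval between $x_k$ and $\tilde x_k$, and define $J_l$ likewise. The chain lies in $\tf^{\,l-k}J_k\cup J_l$. By (D1) at level $\nu$,
\begin{equation}\label{eq:detect}
cr^2\lesssim\sum_{k\le j<l}\Theta(G_j)\lesssim\Theta(J_k)+\Theta(J_l).
\end{equation}
Let $J$ be $J_k$ or $J_l$. Then $J\subset A$ and $|J|\le2\Delta|A|$, because corresponding orbit intervals of $f$ and $\tf$ have equal invariant measure. Each atom $A''\subset A$ of $\tilde P_\nu$ satisfies $\tilde\mu(A'')\ge\tilde\mu(A)/(4r)$, and $\tilde m_{\nu-1}\asymp|A''|$ on $A''$. If $\Delta r\le1/8$, all these atoms have length at least $|A|/(8r)$. If $\Delta r>1/8$, then $J$ is covered by at most $12\Delta r+2\le28\Delta r$ of them. In both cases $\Theta(J)\lesssim\Delta r$, and \eqref{eq:detect} gives $\Delta\gtrsim cr$.
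\end{proof}

\subsection{Creating a bottleneck}

\begin{lemma}\label{lem:large}
There is a perturbation with $E_{n+1}(\tf)\le C_1\epsilon^{-\theta}E_n(f)$, where $C_1\ge1$ is absolute.
\end{lemma}

\begin{proof}
Write $p/q=p_n/q_n$. We treat even $n$, so that $f^q-p>\id$; the odd case is symmetric. Let $s\in[0,1]$ denote the affine coordinate on each floor. Let $\psi$ equal $|I^j|^2s^5(1-s)^5$ on each floor $I^j$ contained in an atom of $\mathcal G$, and zero elsewhere. These floors have total length $\gtrsim1$.

Let $g_1\le g_2$ be two maps, of any rotation numbers, that agree with $f$ at the endpoints of all floors. Their iterates up to time $q$ carry floors to floors with bounded distortion. Replacing $g_1$ by $g_2$ one step at a time, and using $|f^qI^0|\asymp|I^0|$, we get
\begin{equation}\label{eq:compare}
g_2^q(x)-g_1^q(x)\gtrsim|I^0|\sum_{0\le j<q}\frac{(g_2-g_1)(g_1^jx)}{|I^j|}\qquad(x\in I^0).
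\end{equation}
In the coordinates $s$, the maps $g_1^j\colon I^0\to I^j$ are uniformly bi-Lipschitz.

We claim that for some perturbation and some $s_*\in[0,1]$,
\begin{equation}\label{eq:bottle}
\tilde m_n\gtrsim c|I^0|\,s^5(1-s)^5(s-s_*)^2\quad\text{on }I^0.
\end{equation}
Let $c'\defeq c/C$ with $C$ large, and consider $f^{[u]}\defeq f-u\psi$ for $0\le u\le c'$. If $(f^{[c']})^q-p>\id$ on $I^0$, then \eqref{eq:compare} with $g_1=f^{[c']}$ and $g_2=f$ proves the claim with $\tf=f$.

Otherwise, let $u_*$ be the least $u$ for which $(f^{[u]})^q-p$ has a fixed point $z\in I^0$. Put $g_1\defeq f^{[u_*]}$, so that $g_1^q-p\ge\id$ on $I^0$. Define $\zeta\defeq c'\psi\cdot(s-s(g_1^jz))^2$ on $I^j$, and $\zeta\defeq0$ off the floors. This function vanishes on the periodic orbit of $z$, so
\[
\rho(f^{[u_*]}+\zeta)=p/q<\alpha\le\rho(f+\zeta).
\]
Choose $u\in[0,u_*]$ such that $\tf\defeq f^{[u]}+\zeta$ has rotation number $\alpha$. It is a perturbation, and $\tf-g_1\ge\zeta$. Now \eqref{eq:compare} with $g_2=\tf$ proves \eqref{eq:bottle}.

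On an atom $A\supset I^j$ we have $w_n/\tilde w_{n+1}\asymp\alpha_n|A|/\tilde m_n$. Transport \eqref{eq:bottle} to $I^j$ by $\tf^j$, using (D1). Since $7\theta<1$, we obtain, uniformly in $s_*$,
\[
\int_{I^j}\Bigl(\frac{w_n}{\tilde w_{n+1}}\Bigr)^\theta dx\lesssim|A|\Bigl(\frac{\alpha_n}c\Bigr)^\theta
\int_0^1\frac{ds}{(s^5(1-s)^5(s-s_*)^2)^{\theta}}\lesssim\epsilon^{-\theta}|A|.
\]
If $A'\defeq A\setminus I^j$ is nonempty, then $\tilde m_n\asymp|A'|$ on $A'$. The integral over $A'$ is therefore $\lesssim|A'|^{1-\theta}(\alpha_n|A|)^\theta\le\epsilon^{-\theta}|A|$. Multiply by $w_n^{-\theta}$ and sum over $A$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Considering an extremal interval $J$, or its complement in $A$, shows that $\max_Aw_\nu\ge(1+\Delta_f(A))\,w_n|_A$. The same holds for $\tf$. Apply Lemma~\ref{lem:small} to an atom on which $w_n$ is largest. One of the maps $f,\tf$ then satisfies (i).

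In (ii) we have $\nu=n+1$. Let $\mathbb E$ be the Lebesgue average on $A$, and let $X\defeq w_n/w_{n+1}$. Then $\mathbb E(X\mathbf 1_J)=\mu(J)/\mu(A)$ for unions $J\subset A$ of atoms of $P_{n+1}$. By the Cauchy--Schwarz inequality,
\[
\Delta_f(A)^2\le\tfrac14(\mathbb E|X-1|)^2\le1-(\mathbb E\sqrt X)^2.
\]
Hence $\mathbb EX^\theta\le(\mathbb E\sqrt X)^{2\theta}\le1-\theta\Delta_f(A)^2$, and similarly for $\tf$. Average over the two maps of Lemma~\ref{lem:small} and sum over $A$ with weights $|A|w_n^{-\theta}$. One of the two maps satisfies
\[
E_{n+1}\le(1-\gamma_1\min\{1,\epsilon\}^2)E_n(f)
\]
with $\gamma_1>0$ absolute. For small $\gamma$, this proves (ii) when $\epsilon^2\le2C_1^{2/\theta}$. For larger $\epsilon$, Lemma~\ref{lem:large} proves (ii) as soon as $\gamma^2\le C_1^{-2/\theta}/2$.
\end{proof}

\section{A recursive construction with prescribed modulus}\label{sec:constr}

\subsection{The stopping rule}

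Let $(L_n)$ be positive and summable, let $c\ge0$ satisfy $K\defeq2\|c\|_L<\infty$, and let $0<\sigma\le1$. Lemma~\ref{lem:blocks}(ii), applied to the indices with $L_n\le1$, gives
\begin{equation}\label{eq:budget}
\sum_{L_n\in\Omega_i}c_n^2\le(KH_i)^2,\qquad\sum_{L_n\in\Omega_i}(c_n/L_n)^2\le(KH_i')^2.
\end{equation}
In particular, $\sum_{L_n\in\Omega_i}c_n<\infty$ for each $i$. Let $C_0$ be a large absolute constant, fixed below. By dominated convergence, we can choose $n_0\ge3$, independent of $\sigma$, such that $L_n\le1$ and $c_n\le1/10$ for $n\ge n_0$, and
\begin{equation}\label{eq:n0}
\sum_i\min\Bigl\{(C_0+1)KH_i,\ \sum_{n\ge n_0,\ L_n\in\Omega_i}c_n\Bigr\}\le\frac1{10}.
\end{equation}

Start with $F_{n_0}\defeq R_\alpha$. We construct $F_{n+1}=F_n+\xi_n$ as a perturbation of $F_n$ at level $n$ with amplitude $c_n$, supported on atoms of length at least $\sigma L_n$. At any stage we may instead take $\xi_n=0$, and we do so if $c_n=0$. Put
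\[
Y_{n,i}\defeq\sum_{n_0\le l<n,\ L_l\in\Omega_i}\xi_l''.
\]
The induction hypothesis is that, for all $i$,
\begin{equation}\label{eq:Y}
\|Y_{n,i}\|_\infty\le(C_0+1)KH_i,\qquad\|Y_{n,i}'\|_\infty\le(C_0+1)KH_i'/\sigma.
\end{equation}
With \eqref{eq:n0}, it implies $\|F_n''\|_\infty\le1/10$.

Let $L_n\in\Omega_i$. Let $\mathcal G_n$ consist of the atoms $A\in P_n(F_n)$ with
\begin{equation}\label{eq:good}
|A|\ge\sigma L_n,\qquad\sup_A|Y_{n,i}|\le C_0KH_i,\qquad\sup_A|Y_{n,i}'|\le C_0KH_i'/\sigma.
\end{equation}
For $l<n$ we have $P_l(F_n)=P_l(F_l)$. By \eqref{eq:xi}, the functions $\xi_l''$ and $\xi_l'''$ are therefore $l$-packets for $F_n$, of sizes at most $c_l$ and $c_l/(\sigma L_l)$. By (D3), their oscillations on an atom of $P_n$ are at most $C\lambda^{n-l}$ times these bounds. By Lemma~\ref{lem:orth} and \eqref{eq:budget}, both the $L^2$ norm of $Y_{n,i}$ and its oscillation on each atom of $P_n$ are $\lesssim KH_i$. The same holds for $Y_{n,i}'$ with the bound $KH_i'/\sigma$. All these constants are absolute. By Chebyshev's inequality, we can fix $C_0$ so that the atoms violating one of the last two conditions in \eqref{eq:good} have total length at most $1/4$.

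Thus Proposition~\ref{prop:step} applies to $F_n$, $c_n$ and $\mathcal G_n$, provided that
\begin{equation}\label{eq:short}
\text{the atoms of $P_n(F_n)$ shorter than $\sigma L_n$ have total length at most }1/4.
\end{equation}
The resulting $\xi_n$ is supported on $\mathcal G_n$ and satisfies $|\xi_n''|\le KH_i$ and $|\xi_n'''|\le KH_i'/\sigma$. So \eqref{eq:Y} holds at stage $n+1$.

Suppose that \eqref{eq:short} holds at every stage. By \eqref{eq:Y} and Lemma~\ref{lem:blocks}(i), $[F_n'']_\omega\lesssim K/\sigma$. A subsequence therefore converges in $C^2$ to a map $F$ with
\begin{equation}\label{eq:limit}
F\in\mathcal F^{2,\omega}_\alpha,\qquad[F'']_\omega\lesssim K/\sigma,\qquad P_n(F)=P_n(F_n)\quad(n\ge n_0).
\end{equation}
In particular, $F$ and $F_n$ have the same function $w_n$.

\subsection{The two kinds of counterexample}

\begin{proof}[Proof of Theorem~\ref{thm:local}\textup{(i)}]
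Take $L_n=1/q_n$ and $\sigma=1/4$. Then \eqref{eq:short} holds because there are $q_n$ atoms. Let $c$ be given by Lemma~\ref{lem:blocks}(iii). Restrict it to one residue class modulo $14$ on which $\sum a_{n+1}c_n$ still diverges, and scale it so that $K$ is as small as we wish. Whenever $n\ge n_0$ and $c_n>0$, use Proposition~\ref{prop:step}(i). For these $n$ we have $F_{n+14}=F_{n+1}$, so the limit map satisfies
\[
\max w_{n+14}\ge(1+\gamma\min\{1,a_{n+1}c_n\})\max w_n.
\]
Hence $\max w_n\to\infty$, and $h$ is not Lipschitz. By \eqref{eq:limit}, $[F'']_\omega<\varepsilon$ if $K$ is small.
\end{proof}

\begin{proposition}\label{prop:singular}
If \eqref{eq:H2} fails, some $F\in\mathcal F_\alpha^{2,\omega}$ has a singular conjugacy.
\end{proposition}

\begin{proof}
Let $\bar c$ be admissible with $\sum a_{n+1}^2\bar c_n^2=\infty$. Take $L\defeq L(\bar c)$, which is summable by Lemma~\ref{lem:blocks}(iv), and $c\defeq\bar c/\gamma$. Then $q_nL_n\to\infty$. Call $n$ active if $n\ge n_0$, $c_n>0$ and $a_{n+1}\ge100$. Since $\bar c\in\ell^2$, the product $M$ of the factors $(1+a_{n+1}^2\bar c_n^2)^{1/2}$ over inactive $n$ is finite. Choose $\sigma$ with $(2\sigma M)^\theta\le1/4$.

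Use Proposition~\ref{prop:step}(ii) at active stages, and take $\xi_n=0$ at the others. If the construction has reached stage $n$, then
\[
E_n(F_n)\le\prod_{l<n\text{ active}}(1+a_{l+1}^2\bar c_l^2)^{-\theta/2}\le\Bigl(\frac M{q_nL_n}\Bigr)^\theta.
\]
On an atom shorter than $\sigma L_n$ we have $w_n\le2\sigma q_nL_n$. Markov's inequality now gives \eqref{eq:short}, so the construction continues indefinitely.

The limit map has $E_n(F)\to0$. For each $R>0$, the set $\{w_n>R\}$ thus has Lebesgue measure tending to $1$, while its $\mu$-measure is at most $1/R$. So $\mu$ is singular with respect to Lebesgue measure. Equivalently, $h$ is singular.
\end{proof}

\section{Local and global rigidity}\label{sec:rigid}

Let $f\in\mathcal F^{2,\omega}_\alpha$, and put
\[
N\defeq f''/f',\qquad\eta\defeq[N]_\omega<\infty,\qquad\kappa_n\defeq\|Df_n-1\|_\infty.
\]
Since $N$ has mean zero, $V\le\|N\|_\infty\le\eta$. We have $\kappa_{-1}=0$ and $\kappa_n\le e^\eta-1$. We also use the known fact that $\kappa_n\to0$ for every $f\in\mathcal F^2_\alpha$ with irrational $\alpha$; see \cite[Theorem~3.1]{KO89}.

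In this section, $C$ and the implied constants depend only on an upper bound for $\eta$. A constant $C_f$ may depend on $f$ and $\omega$, but it is absolute when $\eta$ is below an absolute threshold.

\subsection{Difference quotients and typical lengths}

Put
\[
W_n\defeq\frac{m_{n-1}}{\delta_{n-1}},\qquad\Lambda_n\defeq\delta_{n-1}\Bigl(\int_\T W_n^3\,d\mu\Bigr)^{1/2}.
\]
Then $W_0=1$, and $W_n\circ h$ is the difference quotient of $h$ with step $q_{n-1}\alpha-p_{n-1}$.

\begin{lemma}\label{lem:W}
For $n\ge0$,
\begin{align}
|W_{n+1}/W_n-1|&\le\kappa_n/\alpha_n+C\kappa_{n-1},\label{eq:W1}\\
\int_\T W_{n+1}^3\,d\mu&\le(1+C\kappa_n^2/\alpha_n^2)\int_\T W_n^3\,d\mu.\label{eq:W3}
\end{align}
\end{lemma}

\begin{proof}
The $\mu$-average of $W_{n+1}$ over $I_{n-1}(x)$ equals the $\mu$-average of $W_n$ over $I_n(x)$. Indeed, both equal the same mixed second difference quotient of a primitive of $h$. Call this value $Z(x)$. By (D2), $Z\asymp W_n$. Since $m_n$ is $\kappa_n$-Lipschitz and $m_n\lesssim m_{n-1}$,
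\[
|W_{n+1}(y)-Z(x)|\le\frac{\kappa_n}{\alpha_n}W_n(x)\quad(y\in I_{n-1}(x)),\qquad
|Z(x)-W_n(x)|\lesssim\kappa_{n-1}W_n(x).
\]
Taking $y=x$ gives \eqref{eq:W1}.

On $I_{n-1}(x)$, the function $X\defeq W_{n+1}/Z(x)-1$ has $\mu$-average zero, with $X\ge-1$ and $|X|\lesssim\kappa_n/\alpha_n$. Since $(1+X)^3=1+3X+X^2(3+X)$, the average of $W_{n+1}^3$ over this interval is at most $(1+C\kappa_n^2/\alpha_n^2)Z(x)^3$. Integrate in $x$ with respect to $\mu$. Jensen's inequality gives $\int Z^3d\mu\le\int W_n^3d\mu$, and \eqref{eq:W3} follows.
\end{proof}

Call $J$ an \emph{$n$-interval} if $\mu(J)=100\delta_{n-1}$, and write $J_j\defeq f^jJ$ for $0\le j<q_n$. By (D1)--(D3),
\begin{equation}\label{eq:lengths}
\sum_j|J_j|\le100,\qquad|J_j|\lesssim\lambda^n,\qquad\sum_j|J_j|^3\lesssim\Lambda_n^2,\qquad
\sum_j|J_j|\,\omega(|J_j|)\lesssim\omega(\Lambda_n).
\end{equation}
The last bound follows from $\omega(s)\le(1+s/\Lambda_n)\omega(\Lambda_n)$ and the Cauchy--Schwarz inequality.

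\subsection{Estimates for return distortion}

For an increasing diffeomorphism $g$, let
\[
B(g,[x,y])\defeq\ln\frac{g(y)-g(x)}{y-x}-\frac12\ln\bigl(g'(x)g'(y)\bigr).
\]
This degenerate cross-ratio distortion satisfies $B(g_2\circ g_1,J)=B(g_2,g_1J)+B(g_1,J)$. For an interval $J$ with midpoint $z_J$, let $k_J(t)\defeq\mathbf 1_J(t)(z_J-t)/|J|$. Then
\[
\int k_J=0,\qquad\int t\,k_J(t)\,dt=-|J|^2/12,\qquad\Var k_J=2.
\]
If $J'\subset J$ and $|J|\le100$, then
\begin{equation}\label{eq:taylor}
B(f,J')=\int Nk_{J'}+\tfrac1{24}N(z_J)^2|J'|^2+O\bigl(\eta|J|^2\omega(|J|)\bigr).
\end{equation}
To see this, put $\ell\defeq\ln f'$. The logarithm of the mean of $e^\ell$ on $J'$ equals the mean of $\ell$, plus half its variance, plus $O(\eta^3|J|^3)$. The variance is $N(z_J)^2|J'|^2/12+O(\eta^2|J|^2\omega(|J|))$. By integration by parts, the mean of $\ell$ minus the average of its two endpoint values is $\int Nk_{J'}$.

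Taking suprema over $n$-intervals $J$, subintervals $J'\subset J$ and $0\le j\le q_n$, define
\begin{gather*}
\beta_n\defeq\sup|B(f^j,J')|,\qquad e_n\defeq\sup\operatorname{osc}_J\ln Df^j,\\
b_n\defeq\sup\Bigl|B(f_n,J')-\frac{|J'|^2}{|J|^2}B(f_n,J)\Bigr|\le2\beta_n.
\end{gather*}
By \eqref{eq:lengths} and \eqref{eq:taylor}, $\beta_n\lesssim\|N\|_{(n)}+\eta\lambda^n$. Lemma~\ref{lem:orth} then gives $\|\beta\|_{\ell^2}\lesssim\eta$.

\begin{lemma}\label{lem:rec}
For all large $n$, and for all $n\ge0$ if $\eta$ is below an absolute threshold,
\begin{equation}\label{eq:rec}
\kappa_n\le Cb_n+\tfrac54\alpha_n\kappa_{n-1}.
\end{equation}
Moreover $\|\kappa\|_{\ell^2}+\|e\|_{\ell^2}\le C_f$, and $b\in\ell^1$ implies $\kappa\in\ell^1$.
\end{lemma}

\begin{proof}
For \eqref{eq:rec}, we may assume that $\kappa_{n-1}$ and $\kappa_n$ are small. Let $u\defeq Df_n-1$, and let $J$ be an $n$-interval on which $|u|$ attains $\kappa_n$. Parametrize $J$ affinely by $[0,1]$. Expanding the logarithms in $B$ gives, for $0\le x<y\le1$,
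\[
T(x,y)\defeq\int_x^yu-\frac{y-x}2\bigl(u(x)+u(y)\bigr)=(y-x)^3B(f_n,J)+O(b_n+\kappa_n^2).
\]
We also have the identity
\[
u(z)-(1-z)u(0)-zu(1)=2\bigl(T(0,1)-T(0,z)-T(z,1)\bigr).
\]
Since $1-z^3-(1-z)^3=3z(1-z)$, it follows that $u=P+O(b_n+\kappa_n^2)$ on $[0,1]$ for a polynomial $P$ of degree at most two.

In the original coordinate, the commutation of $f_n$ and $f_{n-1}$ gives
\[
\Bigl|\int_{I_{n-1}(x)}(Df_n-1)\Bigr|=\Bigl|\int_{I_n(x)}(Df_{n-1}-1)\Bigr|\le\kappa_{n-1}m_n(x).
\]
So, by \eqref{eq:W1}, every interval $I_{n-1}(x)$ contains a point at which
\[
|u|\le\chi\defeq\kappa_{n-1}\bigl(\alpha_n(1+C\kappa_{n-1})+\kappa_n\bigr).
\]
The interval $J$ is a union of $100$ such intervals. Each has relative length at most $1/96$, because $\kappa_{n-1}$ is small. Markov's polynomial inequality $\|P'\|_\infty\le8\|P\|_\infty$ on $[0,1]$ therefore yields
\[
\|P\|_\infty\le\chi+\tfrac1{12}\|P\|_\infty+O(b_n+\kappa_n^2).
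\]
Thus $\kappa_n\le\frac{12}{11}\chi+C(b_n+\kappa_n^2)$. Absorbing the small multiples of $\kappa_n$ proves \eqref{eq:rec}.

Since $(5/4)^2\alpha_n\alpha_{n+1}<25/32$, iteration of \eqref{eq:rec} proves both assertions about $\kappa$.

It remains to show that $e_n\lesssim\beta_n+\kappa_{n-1}$. Let $J=[x,y]$ be an $n$-interval and $v\defeq(Df^j)^{-1/2}$. One endpoint of $J$ is the image of the other under $f_{n-1}^{100}$, which commutes with $f^j$. Hence $|\ln(v(y)/v(x))|\lesssim\kappa_{n-1}$. For every $[x',y']\subset J$ we have $|f^j[x',y']|=e^{O(\beta_n)}(y'-x')/(v(x')v(y'))$. Additivity of length gives, for $z\in J$,
\[
(y-x)v(z)=e^{O(\beta_n)}\bigl((z-x)v(y)+(y-z)v(x)\bigr),
\]
which proves the bound.
\end{proof}

\begin{lemma}[Square-function bound]\label{lem:square}
We have $\|b\|_\Lambda\le C_f\eta$.
\end{lemma}

\begin{proof}
Fix $0<t\le1$. Put $N_2(x)\defeq t^{-1}\int_x^{x+t}N$ and $N_1\defeq N-N_2$. Then $\|N_1\|_\infty\le\eta\omega(t)$ and $\|N_2'\|_\infty\le\eta\omega(t)/t$.

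Let $J$ be an $n$-interval and $J'\subset J$. Put $J_j'\defeq f^jJ'$ and $s_j\defeq|J_j'|/|J_j|$. We have
\[
B(f_n,J')-s_0^2B(f_n,J)=\sum_{j<q_n}\bigl(B(f,J_j')-s_j^2B(f,J_j)\bigr)+\sum_{j<q_n}(s_j^2-s_0^2)B(f,J_j).
\]
Here $|s_j^2-s_0^2|\lesssim e_n$, and $|B(f,J_j)|\lesssim\eta|J_j|\omega(|J_j|)$ by \eqref{eq:taylor}. So the second sum is $O(\eta e_n\omega(\Lambda_n))$.

In the first sum, the terms of \eqref{eq:taylor} containing $N^2$ cancel. That sum therefore equals
\[
\sum_j\int Nu_j+O\bigl(\eta\lambda^n\omega(\Lambda_n)\bigr),\qquad u_j\defeq k_{J_j'}-s_j^2k_{J_j}.
\]
The $u_j$ form an $n$-packet of bounded size, and their first moments vanish. Hence their primitives $U_j$ are supported in $J_j$, have integral zero, and satisfy $\Var U_j\le|J_j|$. By \eqref{eq:lengths}, the $U_j$ form an $n$-packet of size $O(\Lambda_n)$. Integrating the contribution of $N_2$ by parts, we obtain
\[
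b_n\lesssim\|N_1\|_{(n)}+\Lambda_n\|N_2'\|_{(n)}+\eta(e_n+\lambda^n)\omega(\Lambda_n).
\]
Since $\min\{1,t/\Lambda_n\}\,\omega(\Lambda_n)\le\omega(t)$, this gives
\[
b_n\min\{1,t/\Lambda_n\}\lesssim\|N_1\|_{(n)}+t\|N_2'\|_{(n)}+\eta(e_n+\lambda^n)\omega(t).
\]
By Lemmas~\ref{lem:orth} and~\ref{lem:rec}, the right side has $\ell^2$ norm at most $C_f\eta\,\omega(t)$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proposition}\label{prop:adm}
There is an admissible sequence $c$ with $\|c\|_{L(c)}\le C_f\eta$ such that:
\begin{enumerate}
\item if $\sum a_{n+1}^2c_n^2<\infty$, then $h$ is absolutely continuous;
\item if $\sum a_{n+1}c_n<\infty$, then $f$ is $C^1$ linearizable.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $c\defeq C_2b\in\ell^2$ with $C_2$ large. Whenever \eqref{eq:rec} holds, the factor in \eqref{eq:W3} is at most $(1+a_{n+1}^2c_n^2)(1+C\kappa_{n-1}^2)$. By Lemma~\ref{lem:rec},
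\[
\int_\T W_n^3\,d\mu\le C_f\prod_{j<n}(1+a_{j+1}^2c_j^2).
\]
Hence $\Lambda_n\le C_fL_n(c)$, and Lemma~\ref{lem:square} gives $\|c\|_{L(c)}\le C_f\eta$.

The functions $W_n\circ h$ converge in distributions to the derivative of $h$. In case (i) they are bounded in $L^3$, so this derivative belongs to $L^3$. In case (ii), Lemma~\ref{lem:rec} gives first $\sum\kappa_n<\infty$ and then $\sum\kappa_n/\alpha_n<\infty$. By \eqref{eq:W1}, $\ln W_n$ converges uniformly. So the derivative of $h$ is continuous and positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}\textup{(ii)}]
For small $\varepsilon_0$ we have $\eta\le4[f'']_\omega\le4\varepsilon_0/S\le4\varepsilon_0$. Thus Proposition~\ref{prop:adm} gives $\|c\|_{L(c)}\le C\varepsilon_0/S$ with $C$ absolute. Suppose that $q_jL_j(c)\le2$ for all $j\le n$, which is true for $n=0$. Lemma~\ref{lem:blocks}(iii), applied to $(c_0,\dots,c_n,0,\dots)$, gives
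\[
\sum_{j\le n}a_{j+1}c_j\le4S\|c\|_{L(c)}\le4C\varepsilon_0\le\ln2
\]
for small $\varepsilon_0$. It follows that $q_{n+1}L_{n+1}(c)\le2$. By induction $\sum a_{j+1}c_j\le\ln2$, and Proposition~\ref{prop:adm}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Proposition~\ref{prop:adm} proves that \eqref{eq:H1} and \eqref{eq:H2} are sufficient. Proposition~\ref{prop:singular} completes (ii).

Suppose that $c$ is admissible and $\sum a_{n+1}c_n=\infty$. If $\sum a_{n+1}^2c_n^2=\infty$, then Proposition~\ref{prop:singular} gives a singular conjugacy, which is not Lipschitz. Otherwise $L_n(c)\asymp1/q_n$, so $\|c\|_{1/q}<\infty$. Then $S(\alpha,\omega)=\infty$ by Lemma~\ref{lem:blocks}(iii), and Theorem~\ref{thm:local}(i) applies.
\end{proof}

\section{Explicit forms of the criterion}\label{sec:explicit}

Constants may now depend on $\alpha$, $\omega$ and $c$. By the two theorems, \eqref{eq:H1} always implies $S<\infty$. Put $\omega_n\defeq\omega(1/q_n)$, $\mathsf A_n\defeq(a_1^2+\dots+a_n^2)^{1/2}$, and $\mathsf D_k\defeq\{n:2^{-k-1}<\omega_n\le2^{-k}\}$. The series \eqref{eq:series} is comparable to
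\[
\sum_n\omega_n(\mathsf A_{n+1}-\mathsf A_n)
\asymp\sum_{k\ge0}2^{-k}\Bigl(\sum_{\omega_n>2^{-k-1}}a_{n+1}^2\Bigr)^{1/2}
\asymp S^*\defeq\sum_{k\ge0}2^{-k}\Bigl(\sum_{n\in\mathsf D_k}a_{n+1}^2\Bigr)^{1/2}.
\]
The last step uses subadditivity of the square root. The numbers $1/q_n$ with $n\in\mathsf D_k$ lie in at most two blocks, so $S\le2S^*$.

\begin{proof}[Proof of Corollary~\ref{cor:ct}]
A flat block involves at most two of the sets $\mathsf D_k$. A linear block contributes to $S^*$ at most
\[
C\sum_{1/q_n\in\Omega_i}\omega_n\lesssim\frac{\omega(t_i)}{t_i}\sum_{1/q_n\le t_i}\frac1{q_n}\lesssim2^{-i}.
\]
Thus $S^*\lesssim S+1$, and $S<\infty$ is equivalent to $\sum\omega_n/\sqrt{n+1}<\infty$. Since $2\le q_{n+2}/q_n\le C$, this is equivalent to $\mathcal D_{1/2}(\omega)<\infty$. Finally, every $c\in\ell^2$ has $L_n(c)\asymp1/q_n$. So $S<\infty$ implies \eqref{eq:H1} by Lemma~\ref{lem:blocks}(iii).
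\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:log}]
Iterating the hypothesis gives, for some $d>0$,
\begin{equation}\label{eq:slow}
\omega(t)\le CR^d\omega(t^R)\qquad(0<t\le1,\ R\ge1).
\end{equation}
In particular $\omega(t)/t$ is unbounded, so all $t_i$ are positive. A linear block with small $t_i$ cannot contain $t_i^2$, since this would give $\omega(t_i^2)\le2t_i\omega(t_i)$. Hence $\omega\asymp\omega(t_i)$ on $\Omega_i$, uniformly in $i$. It follows that $S\asymp S^*$, so $S<\infty$ is equivalent to \eqref{eq:series}.

Assume that $S<\infty$, and let $c$ be admissible with $L=L(c)$. By Lemma~\ref{lem:blocks}(iv), there is $n_1\ge1$ such that $\ln(1/L_n)\gtrsim n$ for $n\ge n_1$. For such $n$, put $R_n\defeq\ln q_n/\ln(1/L_n)\ge1$. Taking $t=L_n$ in $\|c\|_L$ gives $c_n\lesssim\omega(L_n)$. Since $a_{n+1}\omega_n\le S$, inequality \eqref{eq:slow} yields $a_{n+1}c_n\lesssim R_n^d$. Therefore, for $n>n_1$,
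\[
R_n-1=\frac{\ln(q_nL_n)}{\ln(1/L_n)}\lesssim\frac1n\sum_{j<n}\ln(1+a_{j+1}c_j)\lesssim1+\max_{n_1\le j<n}\ln R_j.
\]
This forces $R\defeq\sup R_n<\infty$.

If $n\ge n_1$ and $1/q_n\in\Omega_i$, then $L_n\le t_i^{1/R}$. Taking $t=t_i^{1/R}$ in $\|c\|_L$ and using \eqref{eq:slow}, we get
\[
\sum_{n\ge n_1,\ 1/q_n\in\Omega_i}c_n^2\lesssim\omega(t_i^{1/R})^2\lesssim\omega(t_i)^2.
\]
The Cauchy--Schwarz inequality in each block now gives $\sum_{n\ge n_1}a_{n+1}c_n\lesssim S$. This proves \eqref{eq:H1}.
\end{proof}

\end{document}
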